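\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cy}[tm]{Corollary}

\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\ham}{Ham}
\DeclareMathOperator{\flux}{Flux}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\sm}{sm}
\newcommand{\Top}{\mathrm{Top}}

\begin{document}
\title[A counterexample to the $C^0$ flux conjecture]{The flux homomorphism, exotic spheres and a counterexample to the $C^0$ flux conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $C^0$ flux conjecture predicts that the Hamiltonian group of a closed symplectic manifold is closed under uniform limits in the identity component of the symplectomorphism group. We disprove it in every even dimension at least $34.$ The counterexamples are homeomorphic to nilmanifolds. We also show that, on a symplectic nilmanifold of each even dimension at least $32,$ a uniform limit of Hamiltonian diffeomorphisms can be a symplectomorphism that is not smoothly isotopic to the identity. Both results come from a family of compactly supported symplectomorphisms of $\R^{24}$ that is detected by $7$-torsion in the groups of homotopy spheres. We end with a consequence for Lagrangian flux.
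\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}
\subsection{The flux conjectures}

Let $(M,\omega)$ be a closed connected symplectic manifold. Denote by $\symp_0(M,\omega)$ the group of symplectomorphisms joined to the identity by a smooth symplectic isotopy, and by $\ham(M,\omega)$ the subgroup of Hamiltonian diffeomorphisms. A symplectic isotopy $\{\psi_r\}_{r\in[0,1]}$ with generating vector fields $X_r$ has flux
\[
\flux(\{\psi_r\}) = \int_0^1 [i_{X_r}\omega]\,dr \in H^1(M;\R).
\]
The fluxes of loops form a subgroup $G_M,$ and Banyaga~\cite{Ba78} identified $\symp_0(M,\omega)/\ham(M,\omega)$ with $H^1(M;\R)/G_M.$

A basic question, going back to that work, is whether a limit of Hamiltonian diffeomorphisms is Hamiltonian. For $C^1$ limits this is the flux conjecture, which is equivalent to the discreteness of $G_M$ and was proved by Ono~\cite{On06}. For uniform limits, the Eliashberg--Gromov theorem says that a limit which is a diffeomorphism is symplectic. The \emph{$C^0$ flux conjecture}~\cite{LMP98} predicts that $\ham(M,\omega)$ is $C^0$-closed in $\symp_0(M,\omega).$

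Lalonde, McDuff and Polterovich~\cite{LMP98} proved the $C^0$ flux conjecture for manifolds of Lefschetz type on which every loop of continuous self-maps has the flux of a symplectic loop. Standard tori are examples. Buhovsky~\cite{Bu14} found further criteria, which cover the symplectically atoroidal case. Our main theorem shows that the conjecture is false in general.

\begin{tm}\label{tm:main}
In every even dimension at least $34$ there exist a closed connected symplectic manifold $(M,\omega)$ and
\[
\psi \in \symp_0(M,\omega)\setminus \ham(M,\omega)
\]
such that $\psi$ is a uniform limit of Hamiltonian diffeomorphisms. The manifold $M$ is homeomorphic to a nilmanifold.
\end{tm}

A companion question is whether $\symp_0$ is $C^0$-closed in the full symplectomorphism group. Jannaud~\cite{Ja21} obtained positive results for Dehn--Seidel twists, and Atallah, Mak and Wu~\cite{AMW25} for a class of rational surfaces. This question also has a negative answer.

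Let $H$ be the circle bundle over $T^2$ with Euler number $7.$ Fix an odd integer $d \geq 5$ and put
\[
B = H \times T^d, \qquad N = B \times T^{24}.
\]
Since $H \times S^1$ is a Kodaira--Thurston manifold~\cite{Th76}, $B$ carries a symplectic form $\omega_B.$ The nilmanifold $N$ has dimension $d + 27 \geq 32.$

\begin{tm}\label{tm:comp}
There is a product symplectic form on $N$ and a symplectomorphism $\chi$ of $N$ that is a uniform limit of Hamiltonian diffeomorphisms, but is not isotopic to the identity through diffeomorphisms.
\end{tm}

Here and below, isotopies of diffeomorphisms are smooth. Give $\symp$ the $C^\infty$ topology, and let $\overline{\symp}$ be its closure in the homeomorphism group, with the $C^0$ topology.

\begin{cy}\label{cy:pi}
The inclusion $\symp \to \overline{\symp}$ is not injective on $\pi_0$ for $N,$ and is not surjective on $\pi_1$ for $M.$
\end{cy}

We have not tried to minimize the dimensions, and our results do not decide either question in lower dimensions.

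\subsection{Exotic spheres}

A compactly supported symplectomorphism of Euclidean space can be rescaled until it is as close to the identity as we wish. To exploit this, we need a family of such maps that remains non-trivial after it is assembled into a single diffeomorphism of a closed manifold.

A smooth family $\Phi : B \to \diff_c(\R^{24})$ is topologically trivial by the Alexander trick. So, it determines a smoothing of $B \times \R^{25},$ and hence a class
\[
\sigma(\Phi) \in [\Sigma^{25}B_+,\Top/O].
\]
The definition is given in Section~\ref{ssec:fam}. The main step toward the preceding theorems is the following.

\begin{tm}\label{tm:family}
There is a smooth family $\Phi : B \to \symp_c(\R^{24})$ of compactly supported symplectomorphisms of the standard symplectic form with $\sigma(\Phi)\neq 0.$
\end{tm}

We begin with a family of loops of exotic diffeomorphisms of $\R^{12}.$ Their cotangent lifts are not compactly supported, but they can be cut off to give compactly supported symplectomorphisms of the complement $W$ of the zero section. This complement contracts conformally onto an isotropic $11$-sphere, which is subcritical. So, the h-principle allows us to embed a neighborhood of the sphere in $\R^{24}$ with a different framing. The change of framing multiplies the smoothing class by an element of the image of the $J$-homomorphism. We prove that the product is non-zero at the prime $7.$ The Euler number of $H$ is chosen so that the product survives on $B.$

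Several ingredients have precedents. Milnor~\cite{Mi64} used the Moore space $S^7\cup_7 e^8$ to show that the tangent bundle is not a topological invariant, and our diffeomorphisms originate in his example. Producing families of diffeomorphisms by compositions in Morlet's model is a method of Burghelea--Lashof~\cite{BL74} and Crowley--Schick--Steimle~\cite{CSS18}. The multiplication of homotopy spheres by stable homotopy classes is due to Bredon~\cite{Br67}. Dimitroglou Rizell and Evans~\cite{DE15} used exotic diffeomorphisms to study symplectomorphisms of cotangent bundles. Casals, Keating and Smith~\cite{CKS18} related exotic spheres to symplectomorphisms of a ball with a non-standard symplectic form. Cutting off a loop of contactomorphisms is a construction of Biran and Giroux; see~\cite{Dr26} for a recent use.

To pass from Theorem~\ref{tm:family} to Theorem~\ref{tm:main}, we form a symplectic mapping torus. The relation between its flux group and its monodromy also underlies the work of Kartal~\cite{Ka21}. Translation once around the base circle has non-zero flux, and a Hamiltonian isotopy brings the resulting map arbitrarily close to the identity. On the other hand, the exotic smooth structure prevents any loop of diffeomorphisms from winding once around that circle. Related restrictions on the symmetries of exotic aspherical manifolds appear in~\cite{BT21}. No holomorphic curves are used.

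\subsection{Lagrangian flux}

Our starting point was Solomon's discussion~\cite[Section 6]{So13} of the flux of Lagrangian paths, where discreteness of the Lagrangian flux group is shown to imply that the Hamiltonian orbit is $C^1$-closed. Further results in the smooth topology are due to Ono~\cite{On08} and Brendel--Chass\'e--Leclercq~\cite{BCL26}. The $C^0$ question for Lagrangians is studied by Atallah--Chass\'e--Leclercq--Shelukhin~\cite{ACLS24}. We do not settle that question. Section~\ref{sec:flux} records what Theorem~\ref{tm:main} implies for the diagonal in $M \times M.$

Section~\ref{sec:b} collects the results from topology that we use. The calculation at the prime $7$ is carried out in Section~\ref{sec:seven}, and Theorem~\ref{tm:family} is proved in Section~\ref{sec:fam}. Section~\ref{sec:p} deduces Theorems~\ref{tm:main} and~\ref{tm:comp} and Corollary~\ref{cy:pi}.

\section{Background}\label{sec:b}
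\subsection{Terminology, notation, and conventions}

We write $\diff_c$ and $\symp_c$ for the groups of compactly supported diffeomorphisms and symplectomorphisms. A family $f : B \to \diff_c(V)$ is \emph{smooth} if
\[
\hat f : B \times V \longrightarrow B \times V, \qquad \hat f(b,z) = (b,f_b(z)),
\]
is a compactly supported diffeomorphism. Homotopies of smooth families are understood in the same sense. The standard symplectic form on $\R^{24}$ is $\omega_0 = d\lambda_0,$ where $\lambda_0$ has linear coefficients. The Hamiltonian vector field $X$ of a function $K$ satisfies $i_X\omega = dK.$

We write $V^+$ for the one-point compactification, and $V_+$ when $V$ is already compact. Square brackets denote based homotopy classes, $\pi^s_*$ denotes stable homotopy, and $\Theta_j$ is the group of homotopy $j$-spheres. The homeomorphism group of $\R^m$ is $\Top(m).$ As usual, $O,\Top$ and $G$ denote the stable groups of orthogonal maps and homeomorphisms and the stable monoid of self-equivalences of spheres. We abbreviate
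\[
F = \Top/O, \qquad F(V) = [V^+,F].
\]
The map $F \to BO$ is a map of infinite loop spaces~\cite{BV68}. So, classes with values in $F$ or $BO$ can be pulled back by stable maps and multiplied by elements of $\pi_*^s.$ We use the same symbol for a map and its suspensions.

\subsection{Smoothings}

Let $V$ be a smooth manifold of dimension at least five. In our applications it is the product of a closed manifold and a Euclidean space. Let $h : V' \to V$ be a homeomorphism from a smooth manifold, and suppose $h$ is a diffeomorphism outside a compact set. There, $dh$ trivializes the virtual bundle $h_*TV' - TV.$ The topological derivative of $h$ extends this trivialization over $V$ at the level of microbundles. These data define a class
\[
\sm(h) \in F(V).
\]
We use the following standard properties~\cite[Essay IV]{KS77}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{it:conc}
The class $\sm(h)$ depends only on the smooth structure that $h$ induces on $V,$ and only up to concordance relative to the complement of a compact set. In particular, precomposing $h$ with a diffeomorphism does not change it.
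\item\label{it:nat}
If $f$ is a diffeomorphism of $V,$ then $f^*\sm(f\circ h) = \sm(h).$ If a smooth structure on $V$ is standard outside a compact subset of an open set $U,$ its class is the pull-back of the class of its restriction to $U$ under the collapse map $V^+ \to U^+.$
\item\label{it:prod}
The class $\sm(h \times \id_{S^1})$ is the pull-back of $\sm(h)$ to $V \times S^1.$
\item\label{it:tan}
The image of $\sm(h)$ in $[V^+,BO]$ is $h_*TV' - TV.$
\end{enumerate}

We also need the topological rigidity of nilmanifolds. See~\cite[Section 15B]{Wa99} and~\cite{FH83}.

\begin{tm}\label{tm:rigid}
Let $V$ be a closed nilmanifold of dimension at least five. A self-equivalence of $V \times [0,1]$ that restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism.
\end{tm}

\begin{cy}\label{cy:rigid}
For $V$ as in Theorem~\ref{tm:rigid}, homotopic homeomorphisms $h_0,h_1 : V' \to V$ satisfy $\sm(h_0) = \sm(h_1).$
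\end{cy}
\begin{proof}
Theorem~\ref{tm:rigid} replaces the track of a homotopy by a homeomorphism $V'\times [0,1] \to V \times [0,1]$ restricting to $h_0$ and $h_1$ at the ends. The induced smooth structure is a concordance.
\end{proof}

\subsection{Families of diffeomorphisms}\label{ssec:fam}

\begin{df}
A \emph{topological trivialization} of $f \in \diff_c(V)$ is an isotopy of homeomorphisms $\{f_\tau\}_{\tau \in \R},$ supported in a fixed compact set, with $f_\tau = \id$ for $\tau \ll 0$ and $f_\tau = f$ for $\tau \gg 0.$ Its \emph{class} is $\sm(h) \in F(V \times \R),$ where $h(z,\tau) = (f_\tau(z),\tau).$
\end{df}

By~\ref{it:conc}, the class is unchanged by a homotopy of the trivialization with fixed ends. Appending a compactly supported smooth isotopy precomposes $h$ with a diffeomorphism, so it does not change the class either. If $V$ is stably parallelized, then by~\ref{it:tan} the image of the class in
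\[
[(V \times \R)^+,BO] = [V^+,O]
\]
is, up to sign, the class of the derivative $df.$

For a smooth family $\Phi : B \to \diff_c(\R^{24}),$ the Alexander isotopy
\begin{equation}\label{eq:alex}
A_\tau(b,z) = (b,\tau\Phi_b(z/\tau)), \quad 0 < \tau \leq 1, \qquad A_0 = \id,
\end{equation}
extended constantly in $\tau,$ is a topological trivialization of $\hat\Phi.$ We define
\[
\sigma(\Phi) \in F(B \times \R^{25}) = [\Sigma^{25}B_+,F]
\]
to be its class. The group of homeomorphisms supported in a given ball is contractible. Hence any topological trivialization of $\hat\Phi$ that is fiberwise over $B$ has class $\sigma(\Phi).$ It follows that $\sigma(\Phi)$ depends only on the homotopy class of $\Phi.$

Our source of families is Morlet's theorem. We refer to~\cite{BL74} and \cite[Essay V]{KS77}, and to~\cite{CSS23} for a discussion of the derivative.

\begin{tm}\label{tm:morlet}
For $m \geq 5$ there is a weak equivalence
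\[
\diff_c(\R^m) \simeq \Omega^{m+1}\big(\Top(m)/O(m)\big).
\]
Up to sign, it identifies the derivative $\diff_c(\R^m) \to \Omega^m O(m)$ with the map induced by the connecting map $\Omega(\Top(m)/O(m)) \to O(m).$ Moreover, $\Top(m)/O(m) \to F$ is $(m+1)$-connected.
\end{tm}

\subsection{Moore spaces}

Let $P^j = S^{j-1}\cup_7 e^j.$ Denote the inclusion of the bottom cell by $i : S^{j-1} \to P^j$ and the collapse to the top cell by $q : P^j \to S^j.$ For $j \geq 4$ there is an exact sequence
\begin{equation}\label{eq:uct}
0 \longrightarrow \pi_j(Y)/7 \overset{q^*}{\longrightarrow} [P^j,Y] \overset{i^*}{\longrightarrow} \{y \in \pi_{j-1}(Y) \mid 7y = 0\} \longrightarrow 0.
\end{equation}
We use the Adams maps~\cite{Ad66}
\[
v : P^{j+12} \longrightarrow P^j.
\]
By~\cite{CN86}, they exist for $j \geq 3$ and can be taken to be suspensions of one another. They induce isomorphisms in reduced complex $K$-theory. Since the groups involved have odd order, they also induce isomorphisms on $[\,\cdot\,,BO].$ The composition
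\[
\alpha = qvi
\]
generates the $7$-primary part of $\pi_{11}^s = \Z/504.$

The first $7$-torsion in $\pi_*^s$ occurs in degree $11,$ and the first outside the image of $J$ occurs in degree $82$~\cite{Ra86}. Also, $\pi_{12}^s = 0,$ and $J : \pi_{11}(O) \to \pi_{11}^s$ is surjective~\cite{Ad66}.

\section{Homotopy spheres at the prime seven}\label{sec:seven}

For $j \geq 5$ we have $\pi_j(F) = \Theta_j.$ By~\cite{KM63} and the preceding paragraph, for $5 \leq j < 82$ the $7$-primary part of $\Theta_j$ is that of the cyclic subgroup $bP_{j+1}.$ It vanishes unless $j + 1 = 4m.$ In that case, up to a power of two, the order of $bP_{4m}$ is $2^{2m-1}-1$ times the numerator of $b_m/m,$ where $b_m$ is the absolute value of the Bernoulli number of index $2m.$ Now
\[
b_2 = \frac{1}{30}, \qquad b_5 = \frac{5}{66}, \qquad b_{11} = \frac{11\cdot 131 \cdot 593}{138},
\]
and
\[
2^3 - 1 = 7, \qquad 2^9 - 1 = 7 \cdot 73, \qquad 2^{21}-1 = 7^2\cdot 127\cdot 337.
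\]
Thus the $7$-primary parts are
\begin{equation}\label{eq:groups}
\pi_7(F)_{(7)} = \Z/7, \qquad \pi_{19}(F)_{(7)} = \Z/7, \qquad \pi_{43}(F)_{(7)} = \Z/49.
\end{equation}

We recall two facts about the fibration $F \to G/O \to G/\Top$ from~\cite{KS77,MM79}. First, the connecting map $\partial : \Omega(G/\Top) \to F$ sends $\pi_{4m}(G/\Top) = \Z$ onto $bP_{4m}$ for $m \geq 2.$ Second, by a theorem of Sullivan, $G/\Top$ and $BO$ are homotopy equivalent after inverting $2.$

The following is essentially Milnor's example~\cite{Mi64}.

\begin{lm}\label{lm:milnor}
There is a map $x_0 : P^8 \to F$ with non-zero image in $[P^8,BO].$
\end{lm}
\begin{proof}
By~\eqref{eq:uct} and~\eqref{eq:groups}, we have $[P^8,F] = \Z/7.$ The same exact sequence gives $[P^9,G/\Top] = 0$ and $[P^8,G] = 0.$ So, both maps
\[
[P^8,F] \longrightarrow [P^8,G/O] \longrightarrow [P^8,BO]
\]
are injective.
\end{proof}

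\begin{pr}\label{pr:product}
If $x \in [P^{20},F]$ is non-zero, then so is $\alpha\cdot x \in [P^{31},F].$
\end{pr}
\begin{proof}
Write $\delta = iq : P^j \to P^{j+1}.$ We first claim that there is an integer $k$ such that, as stable maps $P^{31} \to P^{20},$
\begin{equation}\label{eq:rel}
\delta v = \pm\, \alpha \wedge \id + k\, v\delta.
\end{equation}
Indeed, $\delta v i = i\alpha$ agrees up to sign with $(\alpha \wedge \id)i.$ So, for one choice of sign, $\delta v \mp \alpha\wedge \id = yq$ with $y \in \pi_{31}^s(P^{20}).$ Since $\pi_{12}^s = 0,$ composition with $q$ identifies $\pi_{31}^s(P^{20})$ with the $7$-torsion in $\pi_{11}^s.$ Therefore, this group is generated by $vi,$ and~\eqref{eq:rel} follows.

Suppose $\alpha\cdot x = 0.$ Then also $\alpha\cdot(xv) = 0.$ Applying~\eqref{eq:rel} and its twelfth suspension, we obtain in $[P^{43},F]$ the equalities
\[
x\delta v^2 = k\, xv\delta v = k^2 xv^2\delta = k^2 (xv^2i)q.
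\]
The element $xv^2i \in \pi_{43}(F)$ is annihilated by $7.$ Since $\pi_{43}(F)_{(7)} = \Z/49,$ it is also divisible by $7.$ So, by~\eqref{eq:uct}, we have $x\delta v^2 = 0.$

On the other hand, $\pi_{20}(F)/7 = 0,$ so $xi$ is an element of order $7$ in $\pi_{19}(F).$ By~\eqref{eq:groups}, it is not divisible by $7.$ Hence $x\delta \neq 0$ in $[P^{19},F].$ For $j = 19$ and $j = 43,$ sequence~\eqref{eq:uct} identifies
\[
\partial : [P^{j+1},G/\Top] \longrightarrow [P^j,F]
\]
with the surjection $\Z/7 \to bP_{j+1}/7,$ which is an isomorphism by~\eqref{eq:groups}. These isomorphisms commute with composition by $v^2.$ By the theorems of Sullivan and Adams, composition by $v^2$ is an isomorphism from $[P^{20},G/\Top]$ to $[P^{44},G/\Top].$ Thus $x\delta v^2 \neq 0,$ a contradiction.
\end{proof}

\section{An exotic family of symplectomorphisms}\label{sec:fam}
\subsection{Loops of diffeomorphisms}

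Recall that $B = H \times T^d,$ and note that $H_1(H) = \Z^2 \oplus \Z/7.$

\begin{lm}\label{lm:retract}
There exist a map $u : B_+ \to P^6$ and a stable map $w : P^6 \to B_+$ such that $uw$ is a stable equivalence.
\end{lm}
\begin{proof}
The complex $\Sigma^4H$ is $4$-connected and has dimension $7.$ An element of order $7$ in $\pi_5(\Sigma^4H) = H_1(H)$ extends to a map $w_0 : P^6 \to \Sigma^4H.$ The projection $H_1(H) \to \Z/7$ defines a map $\Sigma^4H \to K(\Z/7,5).$ Since $\pi_6(P^6) = 0,$ the natural map $P^6 \to K(\Z/7,5)$ is $7$-connected. So, there is a lifting $u_0 : \Sigma^4H \to P^6.$ The composition $u_0w_0$ induces an isomorphism on homology, and hence is an equivalence.

The composition $B_+ \to (H \times T^4)_+ \to H \wedge S^4$ has a stable section, because the top cell of a torus splits off stably. Compose $u_0$ with this map and $w_0$ with the section.
\end{proof}

Write points of $\R^{12}$ as $x = (x',x_{12})$ with $x' \in \R^{11}.$ Consider a smooth family $\gamma_{b,y,t} \in \diff_c(\R^{11})$ with $(b,y,t) \in B \times \R^2,$ which is the identity unless $(y,t)$ lies in a fixed compact subset of $(0,1)^2.$ Let
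\[
a_{b,t}(x) \in O(11)
\]
be the orthogonal factor in the polar decomposition of $d\gamma_{b,x_{12},t}(x').$ It defines a based map $a : \Sigma^{13}B_+ \to O(11),$ and thus a class $[a] \in [\Sigma^{14}B_+,BO].$

\begin{lm}\label{lm:gamma}
The family $\gamma$ can be chosen with the following properties.
\begin{enumerate}
\item\label{it:null}
The composition of $a$ with $O(11) \to \Top(11)$ is null-homotopic.
\item\label{it:nonzero}
The class $w^*[a] \in [P^{20},BO]$ is non-zero.
\end{enumerate}
\end{lm}
\begin{proof}
By Theorem~\ref{tm:morlet}, the map $x_0$ of Lemma~\ref{lm:milnor} lifts to $\Top(11)/O(11).$ Form the composition
\[
\Sigma^{14}B_+ \overset{u}{\longrightarrow} P^{20} \overset{v}{\longrightarrow} P^8 \longrightarrow \Top(11)/O(11).
\]
By the same theorem, its adjoint determines a map $\Sigma^2B_+ \to \diff_c(\R^{11}).$ Let $\gamma$ be a smooth representative. Up to homotopy, $a$ factors through the connecting map $\Omega(\Top(11)/O(11)) \to O(11),$ which proves~\ref{it:null}. Up to sign, $[a]$ is the image of $x_0vu$ in $BO.$ Since $v$ and $uw$ induce isomorphisms on $[\,\cdot\,,BO],$ we obtain~\ref{it:nonzero}.
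\end{proof}

Fix such a $\gamma,$ and define
\[
g_{b,t}(x) = (\gamma_{b,x_{12},t}(x'),x_{12}).
\]
For each $b \in B,$ the path $\{g_{b,t}\}_{t \in [0,1]}$ is a loop in $\diff_c(\R^{12}).$

\subsection{Cutting off the cotangent lift}

Identify $\R^{24}$ with $T^*\R^{12},$ and let
\[
W = \{(x,p) \mid p \neq 0\}, \qquad S = \{(0,p) \mid |p| = 1\}.
\]
Writing $p = e^r\xi$ with $|\xi| = 1,$ we obtain coordinates $(x,\xi,r)$ that identify $W$ with $S^{11} \times \R^{13}.$ Let $O(11)$ act on the first eleven coordinates of $\xi,$ and let $\xi_0 \in S^{11}$ be a fixed point. Denote by
\[
j : \R^{13} \longrightarrow W
\]
the inclusion of the slice $\xi = \xi_0.$ It is a proper map.

\begin{pr}\label{pr:kappa}
Let $U$ be a neighborhood of $S.$ There is a smooth family $\kappa : B \to \symp_c(W)$ supported in $U,$ together with a fiberwise topological trivialization of $\hat\kappa$ on $B \times W,$ whose class $\varsigma \in F(B \times W \times \R)$ satisfies
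\[
w^*j^*\varsigma \neq 0 \in [P^{20},F].
\]
\end{pr}
\begin{proof}
\emph{Step 1: the family.} The cotangent lift
\[
(x,p) \longmapsto \big(g_{b,t}(x),\,dg_{b,t}(x)^{-T}p\big)
\]
is a loop of symplectomorphisms of $W$ that commute with translation in $r.$ It is generated by Hamiltonians $K_{b,t}$ that are linear in $p$ and compactly supported in $x.$ Choose a smooth $\rho : \R \to [0,1]$ with $\rho(r) = 0$ for $r \leq 0$ and $\rho(r) = 1$ for $r \geq 1.$ The Hamiltonian vector field of $\rho(r)K_{b,t}$ vanishes for $r \leq 0$ and is invariant under translation for $r \geq 1.$ So, its flow exists for $t \in [0,1]$ and changes $r$ by a bounded amount. Let $\kappa_b$ be its time-one map. A trajectory starting at sufficiently large $r$ is a trajectory of the original loop. Hence $\kappa_b \in \symp_c(W).$

\emph{Step 2: a smooth model.} We claim that $\kappa$ is homotopic, as a family in $\diff_c(W),$ to
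\begin{equation}\label{eq:model}
\kappa'_b(x,\xi,r) = \big(g_{b,r}(x),\,a_{b,r}(x)\xi,\,r\big).
\end{equation}

Consider any family of loops $k_{b,t}$ of diffeomorphisms of $W$ that commute with translation in $r$ and have compact support in $x.$ By a \emph{cutoff} of $k$ we mean a family of time-dependent vector fields, compactly supported in $x,$ that vanish for $r \ll 0$ and agree with the generators of $k$ for $r \gg 0.$ As in Step 1, the time-one maps of a cutoff form a family in $\diff_c(W).$ The cutoffs of $k$ form a convex set, and multiplication by $\rho$ supplies one that depends smoothly on $k.$ So, the homotopy class of the resulting family depends only on that of $k.$

The matrix $dg_{b,t}(x)^{-T}$ is block triangular with diagonal blocks $(d\gamma)^{-T}$ and $1.$ A matrix and its inverse transpose have the same orthogonal factor. Scaling the off-diagonal block to zero and then retracting to the orthogonal factor, we deform the cotangent lift to
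\[
k_{b,t}(x,\xi,r) = \big(g_{b,t}(x),\,a_{b,t}(x)\xi,\,r\big).
\]
The isotopy $(x,\xi,r) \mapsto k_{b,t\rho(r)}(x,\xi,r)$ is generated by a cutoff of $k.$ Its time-one map is~\eqref{eq:model} with $\rho(r)$ in place of $r$ in the subscripts. Linear interpolation between $\rho(r)$ and $r$ proves the claim.

\emph{Step 3: the trivialization.} The map $\kappa'_b$ is the composition of
\[
(x,\xi,r) \mapsto (x,a_{b,r}(x)\xi,r) \quad \text{and} \quad (x,\xi,r) \mapsto (g_{b,r}(x),\xi,r).
\]
The second family is trivialized by the Alexander trick in $x.$ By stereographic projection, the action of $O(11)$ on $S^{11}$ extends to an action of $\Top(11).$ So, the null-homotopy of Lemma~\ref{lm:gamma}\ref{it:null}, which we may take to be stationary near the base point, trivializes the first family. Composing the two and appending the smooth homotopy of Step 2, we obtain a fiberwise topological trivialization of $\hat\kappa.$ Let $\varsigma$ be its class.

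The manifold $B \times W$ is parallelizable, so the image of $\varsigma$ in $BO$ is, up to sign, the class of $d\hat\kappa'.$ The map $\hat\kappa'$ preserves the slice $\xi = \xi_0.$ Along the slice its derivative is block triangular, and the only diagonal blocks other than the identity are $d\gamma$ on $\R^{11}$ and $a$ on $T_{\xi_0}S^{11}.$ Thus the image of $j^*\varsigma$ in $[\Sigma^{14}B_+,BO]$ is $\pm 2[a].$ The group $[P^{20},BO]$ has odd order. So, Lemma~\ref{lm:gamma}\ref{it:nonzero} implies $w^*j^*\varsigma \neq 0.$

\emph{Step 4: the support.} Regarding $p$ as the base coordinate, we have a symplectic identification $W = T^*S^{11} \times T^*\R$ under which $S$ is the zero section times the origin. Scale the fibers of $T^*S^{11}$ by $\epsilon^2$ and the plane $T^*\R$ by $\epsilon.$ This is a conformally symplectic isotopy of $W$ that takes any compact set into $U$ for small $\epsilon.$ Conjugating $\kappa$ by this isotopy, we obtain a homotopic family of symplectomorphisms supported in $U.$ Appending the homotopy to the trivialization does not change $\varsigma.$
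\end{proof}

\subsection{Changing the framing}

\begin{lm}\label{lm:twist}
There is a smooth open embedding $e : W \to \R^{24},$ symplectic near $S,$ such that $de|_S : S \to Sp(24,\R)$ represents a generator of $\pi_{11}(U(12)) = \Z.$
\end{lm}
\begin{proof}
Let $L : S \to U(12)$ represent a generator. Then $L|_{TS} : TS \to \R^{24}$ is an isotropic monomorphism. The Stiefel manifold of $11$-frames in $\R^{24}$ is $12$-connected, so $L|_{TS}$ is homotopic through monomorphisms to the derivative of the inclusion. Since $11 < 12,$ Gromov's h-principle for subcritical isotropic embeddings~\cite[Theorem 12.4.1]{EM02} applies. It gives an isotropic embedding $e_0 : S \to \R^{24}$ with $de_0$ homotopic to $L|_{TS}$ through isotropic monomorphisms.

The group $Sp(24,\R)$ fibers over the space of isotropic $11$-frames. So, $L$ is homotopic to a map $L' : S \to Sp(24,\R)$ with $L'|_{TS} = de_0.$ By the isotropic neighborhood theorem~\cite[Chapter 3]{MS98}, $e_0$ extends to a symplectic embedding of a tubular neighborhood of $S$ with derivative $L'$ along $S.$ Precompose with a diffeomorphism from $W$ to that neighborhood which is the identity near $S.$
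\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:family}]
Let $\iota : W \to \R^{24}$ be the inclusion and let $e$ be as in Lemma~\ref{lm:twist}. Apply Proposition~\ref{pr:kappa} to a neighborhood of $S$ on which $e$ is symplectic. Transporting $\kappa$ by the two embeddings and extending by the identity, we obtain families
\[
\iota_*\kappa,\ e_*\kappa : B \longrightarrow \symp_c(\R^{24}).
\]
Let $c_\iota,c_e : S^{24} \to W^+$ be the collapse maps. The topological trivialization of $\hat\kappa$ can be transported as well, so~\ref{it:nat} gives
\[
\sigma(\iota_*\kappa) = c_\iota^*\varsigma, \qquad \sigma(e_*\kappa) = c_e^*\varsigma.
\]

Since $W^+ = S^{11}_+ \wedge S^{13},$ the Pontryagin--Thom construction identifies $\pi_{24}^s(W^+)$ with the framed bordism group
\[
\Omega_{11}^{\mathrm{fr}}(S^{11}) = \Z \oplus \pi_{11}^s.
\]
The first summand records the degree, and the second is included by $j : S^{13} \to W^+.$ Both $c_\iota$ and $c_e$ correspond to the identity map of $S^{11},$ with stable framings that differ by $de|_S.$ Therefore, stably,
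\[
c_e - c_\iota = j \circ \nu, \qquad \nu = \pm J([de|_S]) \in \pi_{11}^s.
\]
The map $\pi_{11}(U(12)) \to \pi_{11}(O)$ is an isomorphism after inverting $2,$ and $J$ is surjective. So, the $7$-primary component of $\nu$ is a unit multiple of $\alpha.$ The other primary components act trivially on $[P^{20},F].$ By Propositions~\ref{pr:product} and~\ref{pr:kappa},
\[
w^*\big(\sigma(e_*\kappa) - \sigma(\iota_*\kappa)\big) = \pm\,\nu\cdot w^*j^*\varsigma \neq 0.
\]
Thus at least one of the two families has non-zero class $\sigma.$
\end{proof}

\section{Proofs of the main theorems}\label{sec:p}

Fix a family $\Phi$ as in Theorem~\ref{tm:family}. After conjugating by a translation, we may assume that every $\Phi_b$ is the identity on a fixed neighborhood of the origin. Fix also a smooth function $\beta : [0,1] \to [0,1]$ equal to $0$ near $0$ and to $1$ near $1.$

\subsection{The mapping torus}

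Let $Q \subset \R^{24}$ be any open cube centered at the origin that contains the support of the family $\Phi.$ Form $T^{24}$ by identifying the opposite faces of its closure. Then $\hat\Phi$ is a diffeomorphism of $N = B \times T^{24}.$ With $S^1 = \R/\Z,$ define
\begin{equation}\label{eq:M}
M = (N \times \R \times S^1)/\!\sim, \qquad (y,t+1,s) \sim (\hat\Phi(y),t,s).
\end{equation}
The \emph{winding number} of a loop of homeomorphisms of $M,$ based at the identity, is the degree of $t : M \to S^1$ along the orbit of a point. It is independent of the point and is a homotopy invariant of the loop.

\begin{pr}\label{pr:wind}
No smooth loop of diffeomorphisms of $M$ has winding number one.
\end{pr}
\begin{proof}
Let $M_0 = N \times S^1 \times S^1.$ The Alexander isotopy~\eqref{eq:alex} defines a homeomorphism
\[
h : M \longrightarrow M_0, \qquad h(y,t,s) = (A_{\beta(t)}(y),t,s), \quad t \in [0,1].
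\]
Let $\bar\sigma \in F(N \times S^1)$ be the pull-back of $\sigma(\Phi)$ under the collapse of $B \times T^{25}$ to $(B \times Q \times (0,1))^+.$ This collapse has a stable section, so $\bar\sigma \neq 0.$ By~\ref{it:nat} and~\ref{it:prod}, the homeomorphism $\tilde h = h \times \id_{S^1}$ satisfies
\[
\sm(\tilde h) = \pi^*\bar\sigma, \qquad \pi : M_0 \times S^1 \to N \times S^1, \quad \pi(y,t,s,\theta) = (y,t).
\]

Suppose $\{\ell_\theta\}_{\theta \in S^1}$ is a smooth loop with winding number one. Its orbit is a central element of $\pi_1(M) = \pi_1(M_0).$ The manifold $M_0$ is the product of $H$ and a torus, and the center of $\pi_1(H)$ is generated by the circle fiber. So, the same central element is the orbit of a smooth circle action $\zeta_\theta$ on $M_0$ by rotations of that fiber and translations of the torus. It has the form
\[
\zeta_\theta(y,t,s) = (\zeta'_\theta(y),\,t + \theta,\,s + k\theta), \qquad k \in \Z.
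\]
Define diffeomorphisms of $M \times S^1$ and $M_0 \times S^1$ by
\[
\tilde\ell(m,\theta) = (\ell_\theta(m),\theta), \qquad \tilde\zeta(m,\theta) = (\zeta_\theta(m),\theta).
\]
The homeomorphisms $\tilde h\circ\tilde\ell$ and $\tilde\zeta\circ\tilde h$ induce the same map on fundamental groups. Their target is aspherical, so they are homotopic. By Corollary~\ref{cy:rigid} and~\ref{it:conc},
\[
\sm(\tilde\zeta\circ\tilde h) = \sm(\tilde h\circ\tilde\ell) = \sm(\tilde h).
\]
Together with~\ref{it:nat}, this gives
\begin{equation}\label{eq:inv}
(\pi\circ\tilde\zeta)^*\bar\sigma = \pi^*\bar\sigma.
\end{equation}

Restrict~\eqref{eq:inv} to the copy of $N \times S^1$ given by $t = s = 0.$ There, $\pi$ takes values in $N \times \{0\},$ which is collapsed to the base point in the definition of $\bar\sigma.$ So, the right-hand side vanishes. However, $\pi\circ\tilde\zeta$ restricts to the diffeomorphism $(y,\theta) \mapsto (\zeta'_\theta(y),\theta).$ So, the left-hand side does not vanish. This is a contradiction.
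\end{proof}

\subsection{Symplectic fibrations}

We next convert fiberwise symplectomorphisms into symplectomorphisms of the total space. The construction combines the arguments of Thurston~\cite{Th76} and Moser. We need it to be uniform as the supports shrink.

Let $(Z,\omega_Z)$ be a closed symplectic manifold. Let $E \to Z$ be a smooth bundle with fiber $\R^{24}$ and structure group $\symp_c(\R^{24}).$ Outside a compact set, $E$ is identified with $Z \times \R^{24}.$ Let $\lambda$ be a $1$-form on $E,$ equal to $\lambda_0$ outside a compact set, such that $d\lambda$ restricts to $\omega_0$ on the fibers. For a large open cube $Q,$ let $E_Q \subset E$ be the subbundle with fiber $Q.$ Identifying opposite faces, we obtain a torus bundle $\bar E \supset E_Q,$ on which $d\lambda$ defines a closed $2$-form.

\begin{df}
A diffeomorphism $f$ of $E$ is \emph{admissible} if it covers a symplectomorphism $\bar f$ of $Z,$ is symplectic on the fibers, and is \emph{standard}, that is, equal to $\bar f \times \id,$ outside a compact set.
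\end{df}

For admissible $f,$ the form $f^*\lambda - \lambda$ is compactly supported and closed on the fibers. Since $H^1_c(\R^{24}) = 0,$ there is a unique decomposition
\begin{equation}\label{eq:eta}
f^*\lambda - \lambda = dS_f + \eta_f,
\end{equation}
where $S_f$ and $\eta_f$ have compact support and $\eta_f$ vanishes on vertical vectors. Both depend smoothly on $f.$ Norms and distances below refer to a fixed Riemannian metric.

\begin{lm}\label{lm:moser}
Let $\mathcal F$ be a set of admissible maps, all standard outside the same compact set, for which the forms $d\eta_f$ are uniformly bounded. Take $Q$ sufficiently large and $c > 0$ sufficiently small. Then
\[
\omega = \omega_Z + c\,d\lambda
\]
is a symplectic form on $\bar E,$ and each $f \in \mathcal F$ determines a symplectomorphism $f^\sharp$ of $\bar E$ with the following properties.
\begin{enumerate}
\item\label{it:close}
We have $f^\sharp = f \circ m_f,$ where $m_f$ is compactly supported in $E_Q$ and smoothly isotopic to the identity. It moves points a distance at most $C\sup|\eta_f|,$ with $C$ independent of $f.$
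\item\label{it:flux}
If $f_r$ is a smooth path in $\mathcal F,$ then $f_r^\sharp$ is a smooth path. If $X_r$ and $\bar X_r$ generate $f_r^\sharp$ and $\bar f_r,$ then $[i_{X_r}\omega]$ is the pull-back of $[i_{\bar X_r}\omega_Z].$
\end{enumerate}
\end{lm}
\begin{proof}
Choose a cube $Q'$ such that $E,\lambda,$ and all $f \in \mathcal F$ are standard outside $E_{Q'}.$ Then $S_f$ and $\eta_f$ vanish outside $E_{Q'}.$ Let $Q$ contain the closure of $Q'.$

The forms $\Omega = d\lambda + \tau\, d\eta_f,$ for $\tau \in [0,1]$ and $f \in \mathcal F,$ are uniformly bounded, and all restrict to $\omega_0$ on the fibers. So, the $\Omega$-orthogonal complements of the fibers are uniformly transverse to the fibers. The resulting splitting of $T\bar E$ is also orthogonal for $\omega_Z + c\Omega.$ This form equals $c\omega_0$ on the vertical summand, and is an $O(c)$ perturbation of $\omega_Z$ on the horizontal summand. Thus, for a fixed small $c,$ the forms $\omega + c\tau\, d\eta_f$ are symplectic with uniformly bounded inverses. Define vector fields $Y_\tau$ by
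\[
i_{Y_\tau}(\omega + c\tau\, d\eta_f) = -c\,\eta_f,
\]
and let $m_f$ be the time-one map of their flow. By~\eqref{eq:eta}, we have $f^*\omega = \omega + c\,d\eta_f.$ So, Moser's argument gives $m_f^*f^*\omega = \omega.$ Also, $|Y_\tau| \leq C|\eta_f|.$ This proves~\ref{it:close}.

The construction depends smoothly on $f.$ Outside $E_{Q'},$ the form $\omega$ is a product and $f_r^\sharp = \bar f_r \times \id.$ Hence $i_{X_r}\omega$ differs from the pull-back of $i_{\bar X_r}\omega_Z$ by a closed $1$-form with compact support in $E_Q.$ Since $H^1_c(E_Q) = 0,$ we obtain~\ref{it:flux}.
\end{proof}

\begin{lm}\label{lm:shrink}
Suppose there is a fiberwise symplectic trivialization $E \simeq Z \times \R^{24},$ not necessarily standard at infinity. Let $f$ be admissible with $\bar f = \id.$ Then there is a smooth path $\{f_\epsilon\}_{\epsilon \in (0,1]}$ of admissible maps with $f_1 = f$ and $\bar f_\epsilon = \id,$ such that the following hold.
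\begin{enumerate}
\item
All $f_\epsilon$ are standard outside the same compact set, and the forms $d\eta_{f_\epsilon}$ are uniformly bounded.
\item
As $\epsilon \to 0,$ we have $f_\epsilon \to \id$ and $\eta_{f_\epsilon} \to 0$ uniformly.
\end{enumerate}
\end{lm}
\begin{proof}
We work in the given trivialization, with local coordinates $y^l$ on $Z.$ Write $f(y,z) = (y,L_y(z)),$ and set
\[
f_\epsilon(y,z) = (y,\epsilon L_y(z/\epsilon)).
\]
If $D$ is a closed ball about the origin such that $f$ is supported in $Z \times D,$ then $f_\epsilon$ is supported in $Z \times \epsilon D.$ So, the supports lie in one compact set, and $f_\epsilon \to \id.$

Integrating along the fibers, write
\[
\lambda = \lambda_0 + dS + \sum_l \vartheta_l\,dy^l, \qquad f^*\lambda_0 - \lambda_0 = dS' + \sum_l \mu_l\,dy^l,
\]
where $S'$ and $\mu_l$ have compact support. The form $\lambda_0$ is homogeneous of degree two, and $S\circ f_\epsilon - S$ has compact support. So, the uniqueness of decomposition~\eqref{eq:eta} gives
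\[
\eta_{f_\epsilon} = \sum_l \Big(\epsilon^2\mu_l(y,z/\epsilon) + \vartheta_l\big(y,\epsilon L_y(z/\epsilon)\big) - \vartheta_l(y,z)\Big)dy^l.
\]
The coefficients vanish outside $Z \times \epsilon D.$ They are $O(\epsilon),$ and their first derivatives are $O(1).$
\end{proof}

\subsection{Limits of Hamiltonian diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
Let $Z = B \times T^2$ with $\omega_Z = \omega_B + dt \wedge ds.$ Define $E \to Z$ by formula~\eqref{eq:M} with $B \times \R^{24}$ in place of $N.$ For $t \in [0,1],$ put
\[
\lambda = \lambda_0 + \beta(t)(\hat\Phi^*\lambda_0 - \lambda_0).
\]
This defines a $1$-form on $E$ of the required type. For any large $Q,$ the bundle $\bar E$ is the manifold $M$ of~\eqref{eq:M}. Its dimension is $2n = d + 29,$ and we saw in the proof of Proposition~\ref{pr:wind} that it is homeomorphic to a nilmanifold.

Set $\Phi_b^\tau(z) = \Phi_b(\tau z)/\tau$ for $0 < \tau \leq 1,$ and $\Phi_b^0 = \id.$ Since $\Phi_b$ is the identity near the origin, these symplectomorphisms and their inverses are smooth in $(b,\tau,z)$ up to $\tau = 0.$ So,
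\[
(b,z,t,s) \longmapsto \big(b,\Phi_b^{\beta(t)}(z),t,s\big), \qquad t \in [0,1],
\]
is a fiberwise symplectic trivialization of $E.$

The translations $R_r(b,z,t,s) = (b,z,t+r,s)$ are admissible. The map $f = R_1$ covers the identity of $Z,$ so Lemma~\ref{lm:shrink} gives a path $f_\epsilon.$ Apply Lemma~\ref{lm:moser} to
\[
\mathcal F = \{R_r \mid r \in [0,1]\} \cup \{f_\epsilon \mid \epsilon \in (0,1]\}.
\]
We obtain a symplectic form $\omega$ on $M$ and a symplectic isotopy $R_r^\sharp$ from the identity to
\[
\psi = R_1^\sharp = f_1^\sharp.
\]
By Lemma~\ref{lm:moser}\ref{it:flux}, this isotopy has flux $[ds],$ whereas the path $f_\epsilon^\sharp$ is generated by Hamiltonian vector fields. Thus $\psi\circ(f_\epsilon^\sharp)^{-1} \in \ham(M,\omega).$ By Lemmas~\ref{lm:moser}\ref{it:close} and~\ref{lm:shrink}, $f_\epsilon^\sharp \to \id$ uniformly as $\epsilon \to 0,$ and hence so do the inverses. Therefore, $\psi \in \symp_0(M,\omega)$ is a uniform limit of Hamiltonian diffeomorphisms.

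Suppose $\psi$ is Hamiltonian. Following $R_r^\sharp$ by a Hamiltonian isotopy back to the identity, we obtain a smooth symplectic loop with flux $[ds].$ Let $X_\theta$ generate this loop and let $k$ be its winding number. Averaging the winding number over all points with respect to the invariant volume form $\omega^n,$ we calculate
\begin{align*}
k\int_M \omega^n &= \int_0^1\int_M dt(X_\theta)\,\omega^n\,d\theta \\
&= n\int_0^1\int_M dt \wedge i_{X_\theta}\omega \wedge \omega^{n-1}\,d\theta \\
&= n\int_M dt \wedge ds \wedge \omega^{n-1}.
\end{align*}
The form $\omega' = \omega - dt\wedge ds$ is annihilated by $\partial_s,$ so $(\omega')^n = 0.$ It follows that $\omega^n = n\,dt \wedge ds \wedge \omega^{n-1}.$ Thus $k = 1,$ contrary to Proposition~\ref{pr:wind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:comp}]
Take $Z = B,$ $E = B \times \R^{24},$ $\lambda = \lambda_0$ and $f = \hat\Phi.$ Apply Lemma~\ref{lm:shrink} and then Lemma~\ref{lm:moser}. We have $\bar E = N,$ and $\omega = \omega_B + c\,\omega_0$ is a product form. As in the preceding proof, $\chi = f^\sharp$ is the uniform limit of the Hamiltonian diffeomorphisms $\chi\circ(f_\epsilon^\sharp)^{-1}.$

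By Lemma~\ref{lm:moser}\ref{it:close}, $\chi$ is smoothly isotopic to $\hat\Phi.$ If it were smoothly isotopic to the identity, the bundle $M \to T^2$ would be smoothly trivial. Translation in $t$ would then be a smooth loop with winding number one, contrary to Proposition~\ref{pr:wind}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cy:pi}]
In both of the preceding proofs, setting $f_0^\sharp = \id$ extends $f_\epsilon^\sharp$ to a continuous path in $\overline{\symp}.$ On $N,$ this path joins $\chi$ to the identity, which proves the first claim. On $M,$ it closes up the isotopy $R_r^\sharp$ to a loop. Following a point of $M \setminus E_Q,$ we see that this loop has winding number one. By Proposition~\ref{pr:wind}, it is not homotopic to a smooth loop.
\end{proof}

\section{Lagrangian flux}\label{sec:flux}

Let $(M,\omega)$ be the manifold constructed above, and equip $M \times M$ with the form $(-\omega)\oplus\omega.$ Following~\cite[Section 6]{So13}, let $\mathcal L_*$ be the space of oriented Lagrangian submanifolds that are Lagrangian isotopic to the diagonal $\Delta.$ Let $G_* \subset H^1(M;\R)$ be the group of fluxes of loops in $\mathcal L_*$ based at $\Delta.$ A symplectic isotopy and the path of its graphs have the same flux, so $G_M \subset G_*.$

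\begin{cy}
At least one of the following holds.
\begin{enumerate}
\item\label{it:orbit}
The Hamiltonian orbit of $\Delta$ is not closed in $\mathcal L_*$ in the Hausdorff topology.
\item\label{it:groups}
The group $G_*$ is strictly larger than $G_M.$
\end{enumerate}
\end{cy}
\begin{proof}
The graph of $\psi$ belongs to $\mathcal L_*,$ and it is a Hausdorff limit of graphs of Hamiltonian diffeomorphisms. If it is not Hamiltonian isotopic to $\Delta,$ then~\ref{it:orbit} holds. Otherwise, an exact Lagrangian path closes up the graphs of $R_r^\sharp$ to a loop with flux $[ds].$ The proof of Theorem~\ref{tm:main} shows that $[ds] \notin G_M,$ so~\ref{it:groups} holds.
\end{proof}

We do not know which alternative occurs.

\begin{thebibliography}{99}

\bibitem{Ad66} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966), 21--71.

\bibitem{ACLS24} M.~S. Atallah, J.-P. Chass\'e, R. Leclercq, and E. Shelukhin, \emph{Weinstein exactness of nearby Lagrangians: towards the Lagrangian $C^0$ flux conjecture}, arXiv:2410.04158.

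\bibitem{AMW25} M.~S. Atallah, C.~Y. Mak, and W. Wu, \emph{$C^0$-rigidity of the Hamiltonian diffeomorphism group of symplectic rational surfaces}, preprint, 2025.

\bibitem{Ba78} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. \textbf{53} (1978), 174--227.

\bibitem{BV68} J.~M. Boardman and R.~M. Vogt, \emph{Homotopy-everything $H$-spaces}, Bull. Amer. Math. Soc. \textbf{74} (1968), 1117--1122.

\bibitem{Br67} G.~E. Bredon, \emph{A $\pi_*$-module structure for $\Theta_*$ and applications to transformation groups}, Ann. of Math. \textbf{86} (1967), 434--448.

\bibitem{BCL26} J. Brendel, J.-P. Chass\'e, and R. Leclercq, \emph{The Lagrangian flux-monodromy morphism}, arXiv:2607.13900.

\bibitem{Bu14} L. Buhovsky, \emph{Towards the $C^0$ flux conjecture}, Algebr. Geom. Topol. \textbf{14} (2014), 3493--3508.

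\bibitem{BL74} D. Burghelea and R. Lashof, \emph{The homotopy type of the space of diffeomorphisms. I, II}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--50.

\bibitem{BT21} M. Bustamante and B. Tshishiku, \emph{Symmetries of exotic aspherical space forms}, preprint, 2021.

\bibitem{CKS18} R. Casals, A. Keating, and I. Smith, \emph{Symplectomorphisms of exotic discs}, with an appendix by S. Courte, J. \'Ec. polytech. Math. \textbf{5} (2018), 289--316.

\bibitem{CN86} F.~R. Cohen and J.~A. Neisendorfer, \emph{Note on desuspending the Adams map}, Math. Proc. Cambridge Philos. Soc. \textbf{99} (1986), 59--64.

\bibitem{CSS18} D. Crowley, T. Schick, and W. Steimle, \emph{The Gromoll filtration, Toda brackets and positive scalar curvature}, J. Topol. \textbf{11} (2018), 1077--1111.

\bibitem{CSS23} D. Crowley, T. Schick, and W. Steimle, \emph{The derivative map for diffeomorphism of discs: an example}, Geom. Topol. \textbf{27} (2023), 3699--3713.

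\bibitem{DE15} G. Dimitroglou Rizell and J.~D. Evans, \emph{Exotic spheres and the topology of symplectomorphism groups}, J. Topol. \textbf{8} (2015), 586--602.

\bibitem{Dr26} D. Drobnjak, \emph{Exotic symplectomorphisms of strong fillings}, arXiv:2610.22782.

\bibitem{EM02} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. \textbf{48}, Amer. Math. Soc., 2002.

\bibitem{FH83} F.~T. Farrell and W.~C. Hsiang, \emph{Topological characterization of flat and almost flat Riemannian manifolds $M^n$ $(n \neq 3,4)$}, Amer. J. Math. \textbf{105} (1983), 641--672.

\bibitem{Ja21} A. Jannaud, \emph{Dehn--Seidel twist, $C^0$ symplectic topology and barcodes}, preprint, 2021.

\bibitem{Ka21} Y.~B. Kartal, \emph{Dynamical invariants of mapping torus categories}, Adv. Math. \textbf{389} (2021).

\bibitem{KM63} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. \textbf{77} (1963), 504--537.

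\bibitem{KS77} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. \textbf{88}, Princeton Univ. Press, 1977.

\bibitem{LMP98} F. Lalonde, D. McDuff, and L. Polterovich, \emph{On the flux conjectures}, in Geometry, topology, and dynamics, CRM Proc. Lecture Notes \textbf{15}, Amer. Math. Soc., 1998, 69--85.

\bibitem{MM79} I. Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud. \textbf{92}, Princeton Univ. Press, 1979.

\bibitem{MS98} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, second ed., Oxford Univ. Press, 1998.

\bibitem{Mi64} J. Milnor, \emph{Microbundles. I}, Topology \textbf{3} (1964), suppl. 1, 53--80.

\bibitem{On06} K. Ono, \emph{Floer--Novikov cohomology and the flux conjecture}, Geom. Funct. Anal. \textbf{16} (2006), 981--1020.

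\bibitem{On08} K. Ono, \emph{A question analogous to the flux conjecture concerning Lagrangian submanifolds}, Proceedings of G\"okova Geometry-Topology Conference 2007, G\"okova, 2008, 1--14.

\bibitem{Ra86} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem{So13} J.~P. Solomon, \emph{The Calabi homomorphism, Lagrangian paths and special Lagrangians}, Math. Ann. \textbf{357} (2013), 1389--1424.

\bibitem{Th76} W.~P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.

\bibitem{Wa99} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second ed., Math. Surveys Monogr. \textbf{69}, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
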